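\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\title[Isomorphism of group $C^*$-algebras]{The isomorphism problem for $C^*$-algebras of finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

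\begin{document}

\begin{abstract}
We determine the Borel complexity of classifying finitely generated groups up to isomorphism of their $C^*$-algebras. For both the reduced and the full $C^*$-algebra this is a complete orbit equivalence relation, so it is exactly as hard as classifying all separable $C^*$-algebras. The lower bound is attained by torsion-free amenable quotients of a single finitely generated group.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{reduced $C^*$-algebra} $C^*_r(\Gamma)$ of a countable group $\Gamma$ is the norm closure of $\mathbb{C}\Gamma$ acting on $\ell^2(\Gamma)$. The \emph{full $C^*$-algebra} $C^*(\Gamma)$ is the completion of $\mathbb{C}\Gamma$ in its largest $C^*$-norm, and the two agree when $\Gamma$ is amenable. Two groups are \emph{$C^*$-equivalent} if their reduced $C^*$-algebras are isomorphic, and a group is \emph{$C^*$-superrigid} if it is isomorphic to every group $C^*$-equivalent to it. Torsion-free abelian groups are $C^*$-superrigid~\cite{Sch74}, as are finitely generated torsion-free $2$-step nilpotent groups~\cite{EckRau} and certain amalgams~\cite{ChiIoa}. In the other direction, Curda, Hua and Slutsky~\cite{CurHuaSlu} recently used acyclic groups to give the first torsion-free groups that are not $C^*$-superrigid. Their examples are infinite free products.

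Our subject is the classification of finitely generated groups up to $C^*$-equivalence. The study of $C^*$-algebras through Borel reducibility was developed by Farah, Toms and T\"ornquist~\cite{FarTomTor}. Isomorphism of separable $C^*$-algebras reduces to an orbit equivalence relation of a Polish group~\cite{EFPRTT}, and Sabok~\cite{Sab16} proved that every such relation reduces to it. Much less was known for the algebras that come from groups. Superrigidity of abelian groups, together with~\cite{PaoShe}, shows that $C^*$-equivalence of countable groups is at least as complex as graph isomorphism. Isomorphism of finitely generated groups, however, is a countable Borel equivalence relation~\cite{ThoVel}, so for them no superrigidity theorem can give a lower bound beyond that level. (For measure equivalence, a lower bound at that level is due to Ioana and Tucker-Drob~\cite{IoaTuc}.) To our knowledge it was open whether $C^*$-equivalence of finitely generated groups is Borel, and whether even that of countable groups is classifiable by countable structures.

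We answer both questions negatively by finding the exact complexity. \emph{$C^*$-equivalence of finitely generated groups is a complete orbit equivalence relation, already for torsion-free amenable groups} (Theorem~\ref{thm:main}). By Sabok's theorem,  isomorphism of arbitrary separable $C^*$-algebras is therefore Borel reducible to isomorphism of the $C^*$-algebras of these groups.

The plan of the proof comes from Calderoni and Clay~\cite{CalCla}. To study isomorphism of bi-orderable groups, they use a bilinear cocycle on a permutation module to build one finitely generated group with a very large centre, in the tradition of Hall~\cite{Hal54}. They then encode their data in quotients by subgroups of that centre. We build a group $H$ in the same way, except that the acting group also moves the kernel of the central extension, and we encode compact metric spaces in subgroups of this kernel. In~\cite{CalCla} isomorphisms between quotients are induced by automorphisms of the large group. Here they must come from elsewhere, and we obtain them from the classification of nuclear $C^*$-algebras and of their extensions. The cocycle is what makes those theorems applicable. It forces the relevant traces to be supported on the kernel, and it makes the ideal generated by the kernel absorb the Jiang--Su algebra. As in~\cite{Sab16}, the compact space is finally recovered from a simplex of traces.

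\subsection{Organisation of the paper}
In Section~\ref{sec:spaces} we encode compact spaces in simplices of invariant random ideals, and we deduce the main theorem from the existence of a group with two stated properties (Theorem~\ref{thm:conditional}). Section~\ref{sec:group} constructs this group, and Section~\ref{sec:algebras} classifies the $C^*$-algebras of its quotients. Section~\ref{sec:questions} lists some questions.

\section{The spaces, and a Borel reduction}
\label{sec:spaces}

\subsection{Orbit equivalence relations}
Let $E$ and $F$ be equivalence relations on standard Borel spaces. We say that $E$ is \emph{Borel reducible} to $F$ if some Borel map $\theta$ satisfies $x\mathbin{E}y\iff\theta(x)\mathbin{F}\theta(y)$. An \emph{orbit equivalence relation} is one induced by a Borel action of a Polish group.

\begin{definition}
We call $E$ a \emph{complete orbit equivalence relation} if $E$ is Borel reducible to an orbit equivalence relation and every orbit equivalence relation is Borel reducible to $E$.
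\end{definition}

Such a relation is neither Borel nor classifiable by countable structures; see~\cite{Gao09}. We will start from the following example.

\begin{theorem}[Zielinski~\cite{Zie16}]
\label{thm:zielinski}
Homeomorphism of nonempty closed subsets of the Hilbert cube is a complete orbit equivalence relation.
\end{theorem}

As in~\cite{CalCla}, the space of finitely generated groups is the standard Borel space $\mathcal{N}$ of normal subgroups $N$ of the free group $\mathbb{F}_\infty$ that contain all but finitely many of the generators. We identify $N$ with the group $\mathbb{F}_\infty/N$.

\begin{theorem}
\label{thm:main}
The relations $C^*_r(\Gamma)\cong C^*_r(\Gamma')$ and $C^*(\Gamma)\cong C^*(\Gamma')$ on $\mathcal{N}$ are complete orbit equivalence relations. So is their common restriction to the torsion-free amenable groups.
\end{theorem}

The upper bound is routine. Fix $a\in\mathbb{C}\mathbb{F}_\infty$. Its norm in $C^*_r(\mathbb{F}_\infty/N)$ is a lower semicontinuous function of $N$. Its norm in $C^*(\mathbb{F}_\infty/N)$ is upper semicontinuous, by compactness of the space of normalised positive definite functions. So both algebras are Borel functions of $N$ in the parametrisation of~\cite{FarTomTor} by seminorms, and the theorem of~\cite{EFPRTT} quoted in the introduction applies. The rest of the paper proves the lower bound.

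\subsection{Spaces of configurations}
For a nonempty compact metrizable space $K$, let $\Sigma(K)$ be the one-point compactification of
\[
\bigsqcup_{n\geq 1}(K\times\N_+)^n/\Sym(n),\qquad \N_+=\{1,2,\dots\}.
\]
The cone in the next proof is the fan construction of Chang and Gao~\cite{ChaGao}.

\begin{lemma}
\label{lem:cone}
There is a Borel map $W\mapsto K(W)$ on the nonempty closed subsets of the Hilbert cube such that $W$ and $W'$ are homeomorphic if and only if $\Sigma(K(W))$ and $\Sigma(K(W'))$ are.
\end{lemma}

\begin{proof}
Choose, in a Borel way, a dense sequence $(w_n)_{n\geq1}$ in $W$ in which every term is repeated infinitely often. Set
\[
W^\sharp=(W\times\{0\})\cup\{(w_n,1/n):n\geq1\},\qquad K(W)=\{(sx,s):x\in W^\sharp,\ 0\leq s\leq1\},
\]
and identify $[0,1]^\N\times[0,1]^2$ with the Hilbert cube. A homeomorphism between the remainders of two metrizable compactifications of $\N$ extends to the compactifications~\cite{Pel65}. Hence $W\cong W'$ implies $K(W)\cong K(W')$, and so $\Sigma(K(W))\cong\Sigma(K(W'))$.

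For the converse, put $K=K(W)$. The segments over the points $(w_n,1/n)$ form a dense connected subset of $K$. It follows that the non-cut points of $K$ are the tips of these segments and the points of $W\times(0,1]$, and that all other points are cut points. The tips are the isolated points of the set of non-cut points, and they accumulate exactly on a copy of $W$. Thus $K$ determines $W$.

Apart from $\{\infty\}$, each component of $\Sigma(K)$ is a finite-to-one continuous image of some $K^n$, and it is a copy of $K$ when $n=1$. When $n\geq2$, the complement of any finite subset of $K^n$ is connected, so the component has no cut point. The components of $\Sigma(K)$ having a cut point are therefore the copies of $K$.
\end{proof}

\subsection{An amenable group of homeomorphisms}
Every metrizable Choquet simplex is the simplex of invariant measures of a minimal subshift~\cite{Dow91}. Fix a minimal subshift $(Y,T)$ whose set $\mathcal{E}$ of ergodic measures is a Hilbert cube in the weak$^*$ topology, and fix a compatible metric on $\mathcal{E}$. The \emph{topological full group} $[[T]]$ consists of the homeomorphisms $g(y)=T^{n_g(y)}y$ with $n_g\colon Y\to\Z$ continuous. It is amenable~\cite{JusMon}, and its commutator subgroup is finitely generated~\cite{Mat06}. So
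\[
M=\big\langle\, T,\ [[T]]'\,\big\rangle
\]
is a finitely generated amenable group. It preserves every $\mu\in\mathcal{E}$.

The next lemma is of a familiar kind; compare the classification of invariant random subgroups of $[[T]]'$ in~\cite{Zhe19}.

\begin{lemma}
\label{lem:sampling}
\begin{enumerate}
\item An $M$-invariant random closed subset of $Y$ is almost surely finite or equal to $Y$.
\item An $M$-invariant probability measure $\lambda$ on the $n$-tuples of distinct points of $Y$ equals $\int\mu_1\times\dots\times\mu_n\,d\eta$ for some probability measure $\eta$ on $\mathcal{E}^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $r$, choose a Kakutani--Rokhlin partition of $Y$ with atoms of diameter at most $1/r$ and towers of height at least $r$. Let $M_r\leq M$ be the finite group of elements that apply an even permutation to the levels of each tower. Let $\mu_{r,y}$ be the uniform measure on the orbit segment through $y$ that runs from the bottom of its tower to the top. Any weak$^*$ limit of measures $\mu_{r,y_r}$ with $r\to\infty$ is $T$-invariant.

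Suppose that $y_1,\dots,y_n$ lie in different atoms, that $r\geq n+2$, and that $g$ is uniform in $M_r$. Alternating groups of degree at least $n+2$ are $n$-transitive, so the $gy_i$ occupy uniformly chosen distinct levels of their towers. The law of $(gy_1,\dots,gy_n)$ is thus within $n^2/r$ of $\prod_i\mu_{r,y_i}$ in total variation.

(1) Let $U$ be a nonempty clopen set. By minimality, $\mu_{r,y}(U)$ is bounded below by a positive constant for all $y$ and all large $r$. An infinite closed set $\Phi$ meets any given number of atoms once $r$ is large, so the proportion of $g\in M_r$ with $g\Phi\cap U=\emptyset$ tends to $0$. By invariance and dominated convergence, the infinite sets missing $U$ form a null set. There are only countably many $U$.

(2) Averaging $\lambda$ over $M_r$ gives $\lambda=\lim_r\int\prod_i\mu_{r,y_i}\,d\lambda$. Along a subsequence, the law of $(\mu_{r,y_i})_{i\leq n}$ converges to a law on $n$-tuples of invariant measures. So $\lambda$ is a mixture of products of invariant measures, and we decompose each factor into ergodic ones.
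\end{proof}

We now attach heights to the points of $Y$, in order to single out a given closed set of ergodic measures. Let
\[
\Omega_0=Y\times\{c\in\N^\Z:|c(n+1)-c(n)|\leq1\text{ for all }n\},\qquad T(y,c)=(Ty,c(\cdot+1)).
\]
This space is zero-dimensional and is exhausted by the compact open sets $\{c(0)\leq i\}$. The group $M$ acts on it by $g(y,c)=T^{n_g(y)}(y,c)$, with the same orbits as $T$. We call $\Omega\subset\Omega_0$ \emph{admissible} if it is nonempty, closed and invariant, and contains no relatively compact orbit. The Borel structure on closed subsets of $\Omega_0$ is generated by the conditions $\Omega\cap U=\emptyset$, for $U$ compact open.

Let $K\subset\mathcal{E}$ be nonempty and closed. For $i\geq1$, let $E_i$ be the first nonempty clopen subset of $Y$, in a fixed enumeration, such that
\[
\mu(E_i)<4^{-i}\ \text{ for }\mu\in K,\qquad \mu(E_i)>\tfrac12\ \text{ for }\mu\in K_i=\{\mu\in\mathcal{E}:\operatorname{dist}(\mu,K)\geq1/i\}.
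\]
Such a set exists. Indeed, if $\mu$ and $\mu'$ lie in the closed convex hulls of $K$ and $K_i$, then they are mutually singular. So $\inf_\phi(\mu(\phi)+\mu'(1-\phi))=0$, where $\phi$ ranges over the locally constant functions $Y\to[0,1]$. By the minimax theorem, one $\phi$ makes this quantity as small as we like for all such pairs. Take $\{\phi>\frac12\}$, and add a nonempty clopen set of uniformly small measure. (If $K_i$ is empty, the latter set suffices.) Both requirements are open conditions on $K$, so $E_i$ is a Borel function of $K$.

Define
\[
h(y)=\sup\big(\{0\}\cup\{i-|n|:T^ny\in E_i\}\big).
\]
The set $\{h<\infty\}$ is invariant, and for $y$ in it we put $\hat y=(y,(h(T^ny))_{n\in\Z})\in\Omega_0$. Let $\Omega_K$ be the set of $(y,c)\in\Omega_0$ such that, for all $n$ and $i$:
\begin{enumerate}
\item[(a)] if $T^ny\in E_i$, then $c(n)\geq i$;
\item[(b)] if $c(n)=i\geq1$, then $T^ny\in E_i$, or $c(n+1)=i+1$, or $c(n-1)=i+1$.
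\end{enumerate}

\begin{lemma}
\label{lem:heights}
\begin{enumerate}
\item If $h(y)<\infty$ then $\hat y\in\Omega_K$. Conversely, if $(y,c)\in\Omega_K$ and $c(n)$ tends to infinity in neither direction, then $(y,c)=\hat y$.
\item For $\mu\in\mathcal{E}$, the function $h$ is almost everywhere finite if $\mu\in K$, and almost everywhere infinite otherwise.
\item For compact open $U\subset\Omega_0$, the function $\mu\mapsto\mu\{y:\hat y\in U\}$ is continuous on $K$.
\item The set $\Omega_K$ is admissible, and $K\mapsto\Omega_K$ is Borel.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion follows from the definition of $h$. For the second, (a) gives $c(n)\geq h(T^ny)$. If $c(n)>0$, use (b) to step repeatedly to a neighbour where $c$ is larger by one. The steps all go in one direction, so they stop at some $n'$. There $T^{n'}y\in E_{c(n')}$ and $c(n')=c(n)+|n'-n|$, so $h(T^ny)\geq c(n)$.

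(2) and (3). Define $h_j$ like $h$, but using only $E_1,\dots,E_j$. It is finite and locally constant. For $\mu\in K$, the set of $y$ with $h(T^ny)\neq h_j(T^ny)$ for some $|n|\leq n_0$ has measure at most $\sum_{i>j}(2i+2n_0+1)4^{-i}$. This tends to $0$ as $j\to\infty$, uniformly in $\mu\in K$. So $h$ is finite almost everywhere. Since $U$ involves only finitely many coordinates of $c$, the function in (3) is a uniform limit of continuous functions. If $\mu\notin K$, then $\mu(\limsup_iE_i)\geq\frac12$, and $h=\infty$ almost everywhere by ergodicity.

(4) Each instance of (a) and (b) is a clopen condition, so $\Omega_K$ is closed. It is invariant, and it is nonempty by (1) and (2). Every orbit in $Y$ meets every $E_i$, so no orbit in $\Omega_K$ is relatively compact. Finally, $\Omega_K$ misses a compact set if and only if finitely many instances of (a) and (b) already exclude that set. This gives Borelness.
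\end{proof}

\subsection{The space of ideals}
We turn admissible sets into rings by the Krull--Jaffard--Ohm construction of B\'ezout domains; see~\cite{Gil72}. Let $\mathbb{K}$ be the field of fractions of the rational group algebra of the countable torsion-free abelian group $C_c(\Omega_0,\Z)$. The group $M$ acts on $\mathbb{K}$. For a nonzero element $r=\sum_\gamma q_\gamma x^\gamma$ of the group algebra, let $\val(r)\in C_c(\Omega_0,\Z)$ be the pointwise minimum of the $\gamma$ with $q_\gamma\neq0$. At each point of $\Omega_0$ this is a valuation, so it extends to a homomorphism $\val\colon\mathbb{K}^\times\to C_c(\Omega_0,\Z)$. We set $\val(0)=\infty$. Passing to a common denominator shows that
\begin{equation}
\label{eq:generic}
\val(r+qr')=\min(\val(r),\val(r'))\quad\text{for all but finitely many }q\in\Q.
\end{equation}

For admissible $\Omega$, consider the $M$-invariant $\Q$-algebra
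\[
R_\Omega=\{r\in\mathbb{K}:\val(r)\geq0\text{ on }\Omega\}.
\]
Its units are the $r$ with $\val(r)=0$ on $\Omega$. By~\eqref{eq:generic} with $r'=1$, every element of $R_\Omega$ is a difference of two units. The proper ideals of $R_\Omega$, including zero, form a compact subspace $\mathcal{I}(\Omega)$ of $2^{\mathbb{K}}$. We write $\Delta(\Omega)$ for the compact convex set of $M$-invariant probability measures on $\mathcal{I}(\Omega)$.

For a nonzero ideal $\fa$, let $\nu_\fa\colon\Omega\to\N$ be the pointwise minimum of the $\val(r)$ with $r\in\fa$. It is upper semicontinuous, and $\supp\nu_\fa=\{\nu_\fa\geq1\}$ is compact.

\begin{lemma}
\label{lem:ideals}
\begin{enumerate}
\item Every nonzero ideal $\fa$ equals $\{r:\val(r)\geq\nu_\fa\text{ on }\Omega\}$.
\item If $\fa\in\mathcal{I}(\Omega)$ and $F\subset R_\Omega\setminus\{0\}$ is finite, then $m\fa\cap F=\emptyset$ for some $m\in M$.
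\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $r\neq0$ and $\val(r)\geq\nu_\fa$ on $\Omega$. For nonzero $r'\in\fa$, consider the compact set of points of $\Omega$ at which $\val(r')>\val(r)$. These sets have empty intersection, and they are directed downwards by~\eqref{eq:generic}. So one of them is empty, and the corresponding $r'$ divides $r$.

(2) We may assume $\fa\neq0$. By (1) there is $w\in\supp\nu_\fa$. Choose $m$ so that $mw$ lies outside the compact set $\bigcup_{r\in F}\supp\val(r)$.
\end{proof}

\begin{proposition}
\label{prop:simplex}
For nonempty closed $K\subset\mathcal{E}$, the set $\Delta(\Omega_K)$ is affinely homeomorphic to the simplex $\Prob(\Sigma(K))$ of probability measures on $\Sigma(K)$.
\end{proposition}

\begin{proof}
Let $\kappa=[(\mu_1,k_1),\dots,(\mu_n,k_n)]\in\Sigma(K)$. Choose independent points $y_i$ with laws $\mu_i$, and let $p_\kappa\in\Delta(\Omega_K)$ be the law of the ideal
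\begin{equation}
\label{eq:particles}
\{r\in R_{\Omega_K}:\val(r)(\hat y_i)\geq k_i\text{ for }i=1,\dots,n\}.
\end{equation}
Let $p_\infty$ be the point mass at the zero ideal.

We first check that $\kappa\mapsto p_\kappa$ is continuous. It suffices to test on the sets $\{\fa:F\subset\fa\}$, for $F$ a nonempty finite set of nonzero elements. We have
\[
p_\kappa\{\fa:F\subset\fa\}=\prod_{i=1}^n\mu_i\{y:\val(r)(\hat y)\geq k_i\text{ for all }r\in F\},
\]
which is continuous away from $\infty$ by Lemma~\ref{lem:heights}(3). The product vanishes if some $k_i$ is large enough. Moreover, for $r\in F$ the support of $\val(r)$ lies in $\{c(0)<j\}$ for some $j$, so each factor is at most $1-\min_{\mu\in\mathcal{E}}\mu(E_j)<1$. Hence the product tends to $0$ as $\kappa\to\infty$.

We obtain a continuous affine map $\eta\mapsto\int p_\kappa\,d\eta(\kappa)$ from $\Prob(\Sigma(K))$ to $\Delta(\Omega_K)$. Almost surely the $y_i$ are distinct and $y_i$ is generic for $\mu_i$. The function $\nu_\fa$ of the ideal~\eqref{eq:particles} takes the value $k_i$ at $\hat y_i$ and vanishes elsewhere. So a single Borel function recovers $\kappa$ from $p_\kappa$-almost every ideal, and our map is injective.

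For surjectivity, let $p\in\Delta(\Omega_K)$. We may assume that $p$ gives no mass to the zero ideal. Let $\Phi_\fa\subset Y$ be the projection of $\supp\nu_\fa$. Each $\supp\nu_\fa$ lies in some $\{c(0)<j\}$, and then $\Phi_\fa$ misses $E_j$. By Lemma~\ref{lem:sampling}(1), the nonempty set $\Phi_\fa$ is almost surely finite.

By Poincar\'e recurrence, for almost every $\fa$ there is $j$ such that $T^n\supp\nu_\fa\subset\{c(0)<j\}$ for infinitely many positive and infinitely many negative $n$. Lemma~\ref{lem:heights}(1) then gives $\supp\nu_\fa=\{\hat y:y\in\Phi_\fa\}$. By Lemma~\ref{lem:ideals}(1), almost every $\fa$ has the form~\eqref{eq:particles}.

Order the points $y_i$ uniformly at random, and condition on $n$ and $(k_1,\dots,k_n)$. The law of $(y_1,\dots,y_n)$ is $M$-invariant, so it is a mixture of products of ergodic measures by Lemma~\ref{lem:sampling}(2). Since $h(y_i)<\infty$, these ergodic measures lie in $K$ by Lemma~\ref{lem:heights}(2). Thus $p$ is a mixture of the $p_\kappa$.
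\end{proof}

\subsection{Completeness of $C^*$-equivalence}
We can now reduce Theorem~\ref{thm:main} to the existence of one group.

\begin{theorem}
\label{thm:conditional}
Let $H$ be a finitely generated group, and let $\Omega\mapsto A_\Omega$ be a Borel assignment of normal subgroups of $H$ to admissible sets. Assume that, for all admissible $\Omega$ and $\Omega'$:
\begin{enumerate}
\item the group $H/A_\Omega$ is torsion-free and amenable, and
\item $C^*(H/A_\Omega)\cong C^*(H/A_{\Omega'})$ if and only if $\Delta(\Omega)$ and $\Delta(\Omega')$ are affinely homeomorphic.
\end{enumerate}
Then every orbit equivalence relation is Borel reducible to $C^*$-equivalence of finitely generated torsion-free amenable groups.
\end{theorem}

\begin{proof}
Fix a surjection $\mathbb{F}_\infty\to H$ that kills all but finitely many generators, and identify $\mathcal{E}$ with the Hilbert cube. Send a nonempty closed subset $W$ of the Hilbert cube to the preimage of $A_{\Omega_{K(W)}}$. This is a Borel map into $\mathcal{N}$, by Lemmas~\ref{lem:cone} and~\ref{lem:heights}(4). The extreme boundary of $\Prob(\Sigma(K))$ is $\Sigma(K)$. So by (2) and Proposition~\ref{prop:simplex}, the groups assigned to $W$ and $W'$ are $C^*$-equivalent if and only if $\Sigma(K(W))\cong\Sigma(K(W'))$. Now apply Lemma~\ref{lem:cone} and Theorem~\ref{thm:zielinski}.
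\end{proof}

\section{Constructing the group}
\label{sec:group}

\subsection{The kernel}
Let $S$ be the Laurent polynomial ring over $\Z[\frac12]$ in variables $u_{m,i}$, for $m\in M$ and $i\in\Z$. The group $M$ acts on $S$ by $m'u_{m,i}=u_{m'm,i}$. Let $S_0\subset S$ be the subring of polynomials with integer coefficients, and put
\[
A=\bigoplus_{n\in\Z}S\varepsilon_n.
\]
Write $e_{ij}$ for the matrix unit that takes $\varepsilon_j$ to $\varepsilon_i$. Define units $d_n\in S$ by $d_0=1$ and $d_n/d_{n+1}=u_{1,n}$. Let $L_0\leq\Aut(A)$ be generated by $M$, acting on coefficients, and by the $S$-linear maps
\[
t\colon\varepsilon_n\mapsto\varepsilon_{n+1},\qquad d\colon\varepsilon_n\mapsto d_n\varepsilon_n,\qquad 1+e_{01}.
\]
This combines McLain's unitriangular group~\cite{McL54} with Hall's device of storing a sequence in one diagonal operator~\cite{Hal59}.

\begin{lemma}
\label{lem:L}
The group $L_0$ is finitely generated and amenable. It contains $1+se_{ij}$ for all $i<j$ and $s\in S_0$.
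\end{lemma}

\begin{proof}
The finitary upper unitriangular matrices form a locally nilpotent group, the invertible diagonal matrices form an abelian group, and $L_0$ lies in the iterated semidirect product of these with $\langle t\rangle\times M$. So $L_0$ is amenable. Conjugation by $mt^{-i}dt^im^{-1}$ takes $1+se_{01}$ to $1+u_{m,i}se_{01}$. Hence $L_0$ contains $1+se_{01}$ for every Laurent monomial $s$, and so for every $s\in S_0$. Conjugating by $t$ and taking commutators gives the remaining matrices.
\end{proof}

Write $L_0=F/F_0$ with $F$ free of finite rank, and set $L=F/[F_0,F_0]$. This group is finitely generated and amenable, and it is torsion-free by a theorem of Higman~\cite{Hig55}. It acts on $A$ through $L_0$.

\subsection{A central extension}
Let $P=\Z\wr\Z=D\rtimes\langle z\rangle$, where $D$ is free abelian on $\{\delta_j\}_{j\in\Z}$ and $z\delta_jz^{-1}=\delta_{j+1}$. Fix $\sigma\colon\Z\to\Z$ in which every finite word over $\Z$ occurs at arbitrarily large positions. The group $G=L\times P$ acts transitively on $\Xi=L\times\Z\times\Z$. Here $L$ acts by left multiplication on the first coordinate, and
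\[
z(\ell,k,n)=(\ell,k,n+1),\qquad\delta_j(\ell,k,n)=(\ell,k+\sigma(n-j),n).
\]

\begin{lemma}
\label{lem:sigma}
\begin{enumerate}
\item For every $r$, some $\delta_j$ fixes all $(\ell,k,n)$ with $|n|\leq r$.
\item For every finite $F\subset G$ there are arbitrarily large $n$ such that $g\mapsto g(\ell,0,n)$ is injective on $F$ for all $\ell\in L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use a long run of zeros in $\sigma$. For (2), observe that $z^c\prod_j\delta_j^{e_j}$ takes $(\ell,0,n)$ to $(\ell,\sum_je_j\sigma(n-j),n+c)$. Only finitely many vectors $(e_j)$ arise from $F$, and some integer linear functional separates them. Choose $n$ so that the relevant $\sigma(n-j)$ are its coefficients.
\end{proof}

Let $\deg\colon G\to\Z$ be the homomorphism that sends each $\delta_j$ to $1$ and kills $L$ and $z$. Let $B$ be the free $\Z[\frac12]$-module with basis $\{b^+_\xi,b^-_\xi\}_{\xi\in\Xi}$. An element $g=(\ell,p)\in G$ acts on $A$ and $B$ by
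\[
g\cdot a=4^{\deg g}\ell a,\qquad g\cdot b^\pm_\xi=2^{\deg g}b^\pm_{g\xi}.
\]
By Lemma~\ref{lem:sigma}(2), the action on $B$ is faithful. For $\xi=(\ell,k,n)$ put $a_\xi=\ell\varepsilon_0$. Let $f\colon B\times B\to A$ be the bilinear map with
\[
f(b^+_\xi,b^-_\xi)=a_\xi
\]
that vanishes on all other pairs of basis elements. As in~\cite[Section~3]{CalCla}, the cocycle $f$ defines a central extension $B_f=A\times B$ with
\[
(a,b)(a',b')=(a+a'+f(b,b'),\,b+b').
\]
The commutator of these two elements is $f(b,b')-f(b',b)\in A$. Since $f(gb,gb')=gf(b,b')$, the group $G$ acts on $B_f$ coordinatewise by automorphisms. We define
\[
H=B_f\rtimes G,\qquad H_0=H/A=B\rtimes G.
\]

\begin{lemma}
The group $H$ is finitely generated.
\end{lemma}

\begin{proof}
Fix $\xi_0\in\Xi$. By transitivity and Lemma~\ref{lem:sigma}(1), the $G$-conjugates of $(0,b^\pm_{\xi_0})$ include all $(0,2^kb^\pm_\xi)$ with $k\in\Z$ and $\xi\in\Xi$. These generate $B_f$ modulo $A$, and their commutators include all $2^k\ell\varepsilon_0$. The latter generate $A$, since $(1+se_{ij})\varepsilon_j-\varepsilon_j=s\varepsilon_i$ and $\varepsilon_j=t^j\varepsilon_0$.
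\end{proof}

Fix an enumeration $\mathbb{K}^\times=\{r_i\}_{i\in\Z}$. For admissible $\Omega$, define an $M$-equivariant ring homomorphism $S\to R_\Omega$ by
\[
u_{m,i}\mapsto\begin{cases}mr_i&\text{if $r_i$ is a unit of $R_\Omega$},\\ 1&\text{otherwise.}\end{cases}
\]
It maps $S_0$ onto $R_\Omega$, because every element of $R_\Omega$ is a difference of units. Let $I_\Omega$ be its kernel, and set $A_\Omega=I_\Omega A$. This subgroup is central in $B_f$ and $G$-invariant, so it is normal in $H$.

\begin{proposition}
\label{prop:one}
The map $\Omega\mapsto A_\Omega$ is Borel, and each $H/A_\Omega$ is torsion-free and amenable.
\end{proposition}

\begin{proof}
Whether a given element of $A$ lies in $A_\Omega$ depends only on which of finitely many $r_i$ are units of $R_\Omega$. Now $r_i$ is a unit exactly when $\Omega$ misses the compact open set $\supp\val(r_i)$. For the second assertion, $H/A_\Omega$ has a normal series whose factors are the rational vector space $A/A_\Omega$ and the groups $B$, $L$ and $P$.
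\end{proof}

\section{The $C^*$-algebras of the quotients}
\label{sec:algebras}

Throughout this section $\Omega$ is admissible, and
\[
R=R_\Omega,\qquad\Gamma=H/A_\Omega,\qquad N=B_f/A_\Omega,\qquad V=A/A_\Omega=\bigoplus_{n\in\Z}R\varepsilon_n.
\]
So $\Gamma=N\rtimes G$, the subgroup $V$ is central in $N$, and $\Gamma/V=H_0$ does not depend on $\Omega$. We identify $C^*(V)$ with $C(\widehat V)$ and let $X\subset\widehat V$ be the set of nontrivial characters. The ideal
\[
J=J_\Omega=\ker\big(C^*(\Gamma)\to C^*(H_0)\big)
\]
is separable and nuclear. It is the closed span of $C_c(X)\Gamma$, and $C_c(X)$ contains an approximate unit for it. We write $\mathcal{T}(J)$ for its set of tracial states, with the weak$^*$ topology.

\subsection{Ideals and traces}

\begin{lemma}
\label{lem:dynamics}
\begin{enumerate}
\item Every $\Gamma$-orbit in $X$ is dense in $\widehat V$.
\item Every $\Gamma$-invariant Radon measure on $X$ is finite.
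\item The formula $\hat\lambda(v)=p\{\fa:v\in\fa V\}$ defines an affine homeomorphism $p\mapsto\lambda$ from $\Delta(\Omega)$ onto the $\Gamma$-invariant probability measures on $\widehat V$ with $\lambda(X)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V_{<n}=\bigoplus_{j<n}R\varepsilon_j$. For $\chi\in\widehat V$, the ideals $\fa_n(\chi)=\{r:\chi(rV_{<n})=1\}$ decrease to $\fa(\chi)=\{r:\chi(rV)=1\}$, which is proper if and only if $\chi\in X$. We have $\fa_n(t\chi)=\fa_{n-1}(\chi)$, and $\fa(m\chi)=m\fa(\chi)$ for $m\in M$.

Fix an interval $[n,n']$. Let $U$ be the abelian group of finitary matrices $1+\sum r_{ij}e_{ij}$ with $i<n\leq j\leq n'$ and $r_{ij}\in R$. By Lemma~\ref{lem:L}, each of them is induced by an element of $L$. Let $v\in V$ be supported in $[n,n']$, and let $\fb_v$ be the ideal generated by its coordinates. Then $u\mapsto uv-v$ is a homomorphism from $U$ onto $\fb_vV_{<n}$. So, for a F\o lner sequence $(U_k)$ in $U$,
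\begin{equation}
\label{eq:average}
\lim_{k\to\infty}\frac1{|U_k|}\sum_{u\in U_k}\chi(uv)=\begin{cases}\chi(v)&\text{if }\fb_v\subset\fa_n(\chi),\\0&\text{otherwise.}\end{cases}
\end{equation}

(1) Let $\chi\in X$, and take finitely many nonzero vectors supported in $[n,n']$. By Lemma~\ref{lem:ideals}(2), after applying an element of $M$ we may assume that $\fa(\chi)$ contains none of their nonzero coordinates. After applying a power of $t$, the same holds for $\fa_n(\chi)$. The limit~\eqref{eq:average} is then $0$ for all these vectors. So Haar measure is a limit of probability measures carried by the orbit of $\chi$, and this orbit is dense.

(2) Let $\lambda$ be such a measure. The function $\chi\mapsto\max(0,1-2\operatorname{Re}\chi(\varepsilon_0))$ lies in $C_c(X)$, so it has a finite integral $C$. By invariance, the integral is still $C$ when $\varepsilon_0$ is replaced by $u\varepsilon_n$ with $u\in U$. Average over $U_k$. By~\eqref{eq:average} and Fatou's lemma, $\lambda\{\chi:\fa_n(\chi)\neq R\}\leq C$. These sets increase to $X$.

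(3) Given $p$, let $\lambda$ be the $p$-average of the Haar measures of the annihilators $(\fa V)^\perp$. It has the stated Fourier coefficients and is invariant. Also $\lambda(X)=1$, since each $V/\fa V$ is infinite. The map $p\mapsto\lambda$ is continuous and affine. It is injective because the numbers $p\{\fa:F\subset\fa\}$, for $F$ finite, determine $p$.

Conversely, let $\lambda$ be invariant with $\lambda(X)=1$. For $r\in R$, the sets $\{\chi:r\in\fa_n(\chi)\}$ decrease with $n$ and have equal measure. So $\fa_n(\chi)=\fa(\chi)$ almost surely. If $\fb_v\subset\fa(\chi)$ then $\chi(v)=1$, so integrating~\eqref{eq:average} gives $\hat\lambda(v)=\lambda\{\chi:v\in\fa(\chi)V\}$. Take $p$ to be the law of $\fa(\chi)$.
\end{proof}

\begin{lemma}
\label{lem:vanishing}
Let $\tau$ be a tracial state on $C^*(\Gamma)$ whose restriction to $C(\widehat V)$ gives full measure to $X$. Then $\tau(g)=0$ for all $g\in\Gamma\setminus V$.
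\end{lemma}

\begin{proof}
We use an observation of Bekka~\cite{Bek07}: if $g$ has conjugates $g_1,g_2,\dots$ with $\tau(g_i^{-1}g_j)=0$ for $i\neq j$, then $\tau(g)=0$. Indeed, the $g_i$ are orthonormal in the GNS space, and all have inner product $\tau(g)$ with $1$.

No nonzero rational multiple of $a_\xi=\ell\varepsilon_0$ lies in $\fa V$ for a proper ideal $\fa$. By Lemma~\ref{lem:dynamics}(3), $\tau$ vanishes on all such multiples. Let $g\in N\setminus V$. Some $b^\pm_\xi$ has a nonzero coefficient in the image of $g$ in $B$. Conjugating $g$ by $(0,ib^\mp_\xi)$ for $i\geq1$ gives elements that differ by nonzero multiples of $a_\xi$. So $\tau(g)=0$.

Now let $g\notin N$. Choose $b\in B$ with $g^{-1}b\neq b$, and let $g_i$ be the conjugate of $g$ by $(0,ib)$. For $i\neq j$, the element $g_i^{-1}g_j\in N$ has image $(j-i)(g^{-1}b-b)\neq0$ in $B$. So $\tau(g)=0$ by the previous case.
\end{proof}

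\begin{proposition}
\label{prop:J}
Every nonzero ideal of $C^*(\Gamma)$ contains $J$. In particular, $J$ is simple, essential and non-unital. All densely finite lower semicontinuous traces on $J$ are bounded, and $\mathcal{T}(J)$ is affinely homeomorphic to $\Delta(\Omega)$.
\end{proposition}

\begin{proof}
Let $\pi$ be a representation of $C^*(\Gamma)$ that is nonzero on $J$. By Lemma~\ref{lem:dynamics}(1), it is faithful on $C(\widehat V)$. So Haar measure extends to a state on $\pi(C^*(\Gamma))$. Averaging over conjugation by the amenable group $\Gamma$, we may take this state to be tracial. By Lemma~\ref{lem:vanishing} it is the canonical trace of $\Gamma$, which is faithful. Thus $\pi$ is faithful, and the first two assertions follow.

A densely finite lower semicontinuous trace on $J$ is finite on $C_c(X)$, which lies in the Pedersen ideal. It therefore defines an invariant Radon measure on $X$, which is finite by Lemma~\ref{lem:dynamics}(2). As $C_c(X)$ contains an approximate unit for $J$, the trace is bounded.

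A tracial state on $J$ extends uniquely to a tracial state on $C^*(\Gamma)$, and the extension gives full measure to $X$. By Lemma~\ref{lem:vanishing} it is the conditional expectation onto $C(\widehat V)$ followed by an invariant probability measure on $X$. Each such measure arises in this way. With Lemma~\ref{lem:dynamics}(3), we obtain a continuous affine bijection from the compact set $\Delta(\Omega)$ onto $\mathcal{T}(J)$.
\end{proof}

\subsection{Absorbing the Jiang--Su algebra}
A $C^*$-algebra $\mathcal{A}$ is \emph{$\JS$-stable} if $\mathcal{A}\cong\mathcal{A}\otimes\JS$, where $\JS$ is the Jiang--Su algebra. We need four known facts.
\begin{enumerate}
\item[(Z1)] A separable $\mathcal{A}$ is $\JS$-stable if there are completely positive contractions $\psi\colon\JS\to\mathcal{A}$ that make
\[
\|a\psi(1)-a\|,\qquad\|[a,\psi(x)]\|,\qquad\|a(\psi(xx')-\psi(x)\psi(x'))\|
\]
arbitrarily small on any given finite sets of $a\in\mathcal{A}$ and $x,x'\in\JS$~\cite[Proposition~4.1]{HirRorWin}.
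\item[(Z2)] A separable $C(C)$-algebra over a finite-dimensional compact metrizable space $C$ is $\JS$-stable if all its fibres are~\cite[Theorem~4.6]{HirRorWin}.
\item[(Z3)] If a separable unital $\mathcal{A}$ unitally contains a subhomogeneous algebra without characters, then $\mathcal{A}^{\otimes\infty}$ is $\JS$-stable~\cite{DadTom}. This applies to every noncommutative rotation algebra, rational or irrational.
\item[(Z4)] Every action $\gamma$ of a countable amenable group on $\JS$ is cocycle conjugate to $\gamma\otimes\mathrm{id}_\JS$~\cite[Theorem~C]{Sza21}.
\end{enumerate}

For $\Theta\subset\Xi$, let $N_\Theta$ be the preimage in $N$ of the $\Z[\frac12]$-span of $\{b^\pm_\xi\}_{\xi\in\Theta}$. Then $gN_\Theta g^{-1}=N_{g\Theta}$ for $g\in G$, and disjoint sets give commuting subgroups. Since $V$ is central in $N$, the algebra $C^*(N_\Theta)$ is a $C(\widehat V)$-algebra. We denote its restriction to a compact set $C\subset\widehat V$ by $C^*(N_\Theta)_C$. Conjugation by $g$ induces an isomorphism $\alpha_g\colon C^*(N_\Theta)_C\to C^*(N_{g\Theta})_{gC}$.

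\begin{lemma}
\label{lem:local}
Let $C\subset X$ be compact, and let $F\subset G$ and $\Theta_0\subset\Xi$ be finite. There are a set $\Theta\subset\Xi$ and a unital $*$-homomorphism $\JS\to C^*(N_\Theta)_C$ such that the sets $g\Theta$, for $g\in F$, are pairwise disjoint and disjoint from $\Theta_0$.
\end{lemma}

\begin{proof}
The vectors $\ell\varepsilon_0$ generate the group $V$. By compactness there is a periodic sequence $(\ell_j)_{j\geq1}$ in $L$ such that every $\chi\in C$ is nontrivial on some $\ell_j\varepsilon_0$. Put $\xi_j=(\ell_j,0,n_j)$ and $\Theta=\{\xi_j\}_{j\geq1}$, where the $n_j$ satisfy Lemma~\ref{lem:sigma}(2) and increase rapidly. An element of $F$ changes third coordinates by a bounded amount, so the disjointness conditions hold.

Let $V_0$ be the finitely generated group spanned by the $\ell_j\varepsilon_0$. Let $\Lambda\leq N_\Theta$ be generated by $V_0$ and the $(0,b^\pm_{\xi_j})$, and let $C_0$ be the image of $C$ in the torus $\widehat{V_0}$. The fibre of $C^*(\Lambda)$ at $\chi\in C_0$ is the tensor product over $j$ of the rotation algebras with commutators $\chi(\ell_j\varepsilon_0)$. One noncommutative rotation algebra occurs infinitely often, so the fibre is $\JS$-stable by (Z3). By (Z2), the unital algebra $C^*(\Lambda)_{C_0}$ is $\JS$-stable, so it contains $\JS$ unitally. It also maps unitally to $C^*(N_\Theta)_C$.
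\end{proof}

\begin{proposition}
\label{prop:Z}
The ideal $J$ is $\JS$-stable.
\end{proposition}

\begin{proof}
It suffices to verify (Z1) for finitely many elements $a=\phi ng$, with $\phi\in C_c(X)$ of norm at most one, $n\in N$ and $g\in G$. Fix these, a finite subset of $\JS$, and $\epsilon>0$. Let $F_0$ be the set of the $g$ that occur, and choose a finite $\Theta_0$ such that $N_{\Theta_0}$ contains all the $n$.

Let $\gamma$ be the Bernoulli shift of $G$ on $\JS^{\otimes G}\cong\JS$. Apply (Z4), and take asymptotically central unital embeddings of $\JS$ into the extra tensor factor. They asymptotically commute with the cocycle, so they give asymptotically $\gamma$-invariant unital embeddings $\JS\to\JS^{\otimes G}$. Compose one of them with the conditional expectation onto $\JS^{\otimes F_1}$, for a large finite $F_1\subset G$. We obtain a unital completely positive map $\psi_0\colon\JS\to\JS^{\otimes F_1}$ such that
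\[
\|\psi_0(xx')-\psi_0(x)\psi_0(x')\|<\epsilon,\qquad\|\gamma_g(\psi_0(x))-\psi_0(x)\|<\epsilon
\]
for $g\in F_0$ and $x,x'$ in our finite set.

Choose $\phi_0\in C_c(X)$, with $0\leq\phi_0\leq1$, that equals $1$ on $\supp\phi\cup g^{-1}\supp\phi$ for each of our elements $a$. Put $C=\supp\phi_0$ and $F=F_1\cup F_0F_1$. Apply Lemma~\ref{lem:local} to $C'=\bigcup_{k\in F}k^{-1}C$, $F$ and $\Theta_0$, obtaining $\rho\colon\JS\to C^*(N_\Theta)_{C'}$. For $k\in F$ we have $C\subset kC'$, so $\alpha_k\circ\rho$ induces a unital $*$-homomorphism $\JS\to C^*(N)_C$. The ranges of these maps commute with each other and with $N_{\Theta_0}$. They therefore define
\[
\Psi\colon\JS^{\otimes F}\to C^*(N)_C.
\]
For $g\in F_0$ and $y\in\JS^{\otimes F_1}$, the elements $\alpha_g(\Psi(y))$ and $\Psi(\gamma_g(y))$ have the same restriction to $C\cap gC$, as one sees on elementary tensors.

Multiplication by a continuous function supported in $C$ is a well-defined map from $C^*(N)_C$ to $J$. So $\psi(x)=\phi_0\Psi(\psi_0(x))$ is a completely positive contraction $\JS\to J$. Both $\phi_0$ and $\alpha_g(\phi_0)$ equal $1$ on $\supp\phi$, which lies in $C\cap gC$. Hence $a\psi(1)=a$, and
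\begin{align*}
[a,\psi(x)]&=\phi n\,\Psi\big(\gamma_g(\psi_0(x))-\psi_0(x)\big)\,g,\\
a\big(\psi(xx')-\psi(x)\psi(x')\big)&=\phi n\,\Psi\big(\gamma_g(\psi_0(xx')-\psi_0(x)\psi_0(x'))\big)\,g.
\end{align*}
Both have norm less than $\epsilon$.
\end{proof}

\subsection{$K$-theory}
For countable torsion-free amenable groups $\Lambda$, the assembly map $K_*(B\Lambda)\to K_*(C^*(\Lambda))$ is a natural isomorphism~\cite{HigKas,MisVal}. By the Atiyah--Hirzebruch spectral sequence, a homomorphism of such groups that is an isomorphism on integral homology is an isomorphism on $K_*(C^*(\cdot))$, and the same holds rationally. Moreover, $C^*(\Lambda)$ satisfies the universal coefficient theorem (UCT)~\cite{Tu99}. By the two-out-of-three property, so do $J$ and the augmentation ideal $C^*_0(\Lambda)$, the kernel of the trivial representation.

\begin{proposition}
\label{prop:K}
The ideal $J$ is $KK$-equivalent to zero, and the inclusion $G\leq H_0$ induces an isomorphism $K_*(C^*_0(G))\otimes\Q\to K_*(C^*_0(H_0))\otimes\Q$.
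\end{proposition}

\begin{proof}
We first show that
\begin{equation}
\label{eq:kill}
H_*\big(G;\textstyle\bigwedge^iB\otimes\bigwedge^qV\otimes\Q\big)=0\qquad\text{whenever }i+q\geq1.
\end{equation}
Since $D$ is normal in $G$, it suffices to prove this with $D$ in place of $G$. Let $B_r$ be the $D$-submodule spanned by the $b^\pm_{(\ell,k,n)}$ with $|n|\leq r$. Homology commutes with direct limits, so we may replace $B$ by $B_r$. By Lemma~\ref{lem:sigma}(1), some $\delta_j$ then acts on the coefficients as the scalar $2^{i+2q}\neq1$. It also acts trivially on the homology of the abelian group $D$. That homology is a rational vector space, so it vanishes.

The homology of a torsion-free abelian group is its exterior algebra, and $\bigwedge^qV$ is a rational vector space for $q\geq1$. So~\eqref{eq:kill} and the Lyndon--Hochschild--Serre spectral sequence of $B\trianglelefteq H_0$ give $H_*(H_0;H_q(V))=0$ for $q\geq1$. By the spectral sequence of $V\trianglelefteq\Gamma$, the map $\Gamma\to H_0$ is an isomorphism on integral homology. Thus $K_*(J)=0$, and the first assertion follows from the UCT.

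The case $q=0$ of~\eqref{eq:kill} shows that $H_0\to G$ is an isomorphism on rational homology. So is its section $G\to H_0$, which gives the second assertion.
\end{proof}

\subsection{Classification}
We write $\mathcal{M}(J)$ for the multiplier algebra and $\mathcal{Q}(J)=\mathcal{M}(J)/J$ for the corona. A non-unital separable simple $C^*$-algebra has \emph{continuous scale} if it has an approximate unit $(e_n)$ with $e_{n+1}e_n=e_n$ such that, for every nonzero positive $a$, the element $e_m-e_n$ is Cuntz subequivalent to $a$ for all sufficiently large $m>n$. We use two classification theorems.

\begin{theorem}[Elliott--Gong--Lin--Niu~\cite{EGLN}, with~\cite{CasEvi}]
\label{thm:EGLN}
Separable, simple, nuclear, $\JS$-stable $C^*$-algebras that are $KK$-equivalent to zero and have a nonzero trace are classified by their cones of densely finite lower semicontinuous traces, together with the norm function on these cones. They are inductive limits of Razak algebras, and so have stable rank one.
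\end{theorem}

The second theorem builds on the work of Lin and Ng~\cite{LinNg} on extensions by the Razak--Jacelon algebra.

\begin{theorem}[Gabe--Lin--Ng~{\cite[Sections~4 and~5]{GabLinNg}}]
\label{thm:GLN}
Let $\mathcal{B}$ be a non-unital separable simple $C^*$-algebra with continuous scale.
\begin{enumerate}
\item If $\mathcal{A}$ is separable and nuclear, then two non-unital injective $*$-homomorphisms $\mathcal{A}\to\mathcal{Q}(\mathcal{B})$ with the same class in $KK(\mathcal{A},\mathcal{Q}(\mathcal{B}))$ are conjugate by the image of a unitary in $\mathcal{M}(\mathcal{B})$.
\item If $\mathcal{B}$ is also nuclear and has strict comparison and stable rank one, then $K_1(\mathcal{M}(\mathcal{B}))=0$, and evaluation on traces identifies $K_0(\mathcal{M}(\mathcal{B}))$ with the space $\Aff\mathcal{T}(\mathcal{B})$ of continuous real affine functions on $\mathcal{T}(\mathcal{B})$.
\end{enumerate}
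\end{theorem}

\begin{lemma}
\label{lem:corona}
The ideal $J$ has continuous scale. Moreover, $K_1(\mathcal{Q}(J))=0$ and $K_0(\mathcal{Q}(J))\cong K_0(\mathcal{M}(J))\cong\Aff\mathcal{T}(J)$.
\end{lemma}

\begin{proof}
Being simple, nuclear and $\JS$-stable, $J$ has strict comparison~\cite{Ror04,EllRobSan}. Take an approximate unit $(e_n)$ in $C_c(X)$ with $e_{n+1}e_n=e_n$. For $m>n$ and $\tau\in\mathcal{T}(J)$, the dimension function of $\tau$ satisfies $d_\tau(e_m-e_n)\leq1-\tau(e_{n-1})$. Since $\mathcal{T}(J)$ is compact, this tends to $0$ uniformly by Dini's theorem. For nonzero positive $a$, compactness and simplicity give $\inf_\tau d_\tau(a)>0$. So $J$ has continuous scale. It has stable rank one by Theorem~\ref{thm:EGLN}. The remaining assertions follow from Theorem~\ref{thm:GLN}(2) and $K_*(J)=0$.
\end{proof}

\begin{proposition}
\label{prop:two}
Let $\Omega$ and $\Omega'$ be admissible. Then $C^*(H/A_\Omega)\cong C^*(H/A_{\Omega'})$ if and only if $\Delta(\Omega)$ and $\Delta(\Omega')$ are affinely homeomorphic.
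\end{proposition}

\begin{proof}
Write $\Gamma'$ and $J'$ for the group and ideal attached to $\Omega'$. By Proposition~\ref{prop:J}, an isomorphism $C^*(\Gamma)\to C^*(\Gamma')$ carries the smallest nonzero ideal $J$ onto $J'$. It therefore induces an affine homeomorphism between $\Delta(\Omega)$ and $\Delta(\Omega')$.

Conversely, suppose that these simplices are affinely homeomorphic. By Proposition~\ref{prop:J}, they are compact bases for the cones of traces on $J$ and $J'$, consisting of the traces of norm one. So $J\cong J'$ by Propositions~\ref{prop:Z} and~\ref{prop:K} and Theorem~\ref{thm:EGLN}. Fix an isomorphism and use it to identify $J'$ with $J$. We then have two essential extensions
\[
0\to J\to C^*_0(\Gamma)\to C^*_0(H_0)\to0,\qquad0\to J\to C^*_0(\Gamma')\to C^*_0(H_0)\to0,
\]
with injective Busby maps $\beta,\beta'\colon C^*_0(H_0)\to\mathcal{Q}(J)$. These maps are non-unital: $H_0$ surjects onto $\Z$, so $C^*_0(H_0)$ has no unit.

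Since $G\leq\Gamma$, the restriction of $\beta$ to $C^*_0(G)$ lifts to the action of $C^*_0(G)$ on $J$ by multipliers. By Lemma~\ref{lem:vanishing}, every $\tau\in\mathcal{T}(J)$, extended to $\mathcal{M}(J)$, restricts to the canonical trace $\tau_G$ on $C^*(G)$. So under the identification of Lemma~\ref{lem:corona}, $\beta_*$ sends the image of $x\in K_0(C^*_0(G))$ to the constant function $(\tau_G)_*(x)$. The same is true of $\beta'_*$. The group $\Aff\mathcal{T}(J)$ is torsion-free, so Proposition~\ref{prop:K} gives $\beta_*=\beta'_*$ on all of $K_0(C^*_0(H_0))$.

Since $K_0(\mathcal{Q}(J))$ is divisible and $K_1(\mathcal{Q}(J))=0$, the UCT shows that $\beta$ and $\beta'$ have the same $KK$-class. By Theorem~\ref{thm:GLN}(1) they are conjugate by a unitary multiplier, and so $C^*_0(\Gamma)\cong C^*_0(\Gamma')$. Adjoining units gives $C^*(\Gamma)\cong C^*(\Gamma')$.
\end{proof}

Propositions~\ref{prop:one} and~\ref{prop:two} show that $H$ satisfies the hypotheses of Theorem~\ref{thm:conditional}. This completes the proof of Theorem~\ref{thm:main}.

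\section{Further questions}
\label{sec:questions}

Our construction uses a topological full group, because its high transitivity is what makes Lemma~\ref{lem:sampling} true. As a result our groups are not solvable, and we have made no attempt to order them. The groups of~\cite{CalCla} suggest the following.

\begin{question}
Is $C^*$-equivalence a complete orbit equivalence relation on finitely generated bi-orderable groups? On finitely generated solvable groups?
\end{question}

All the complexity in Theorem~\ref{thm:main} is carried by the traces of a proper ideal. A different invariant would be needed when there are no such ideals.

\begin{question}
What is the complexity of $C^*$-equivalence on finitely generated groups whose reduced $C^*$-algebras are simple?
\end{question}

\end{document}
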